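\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{bthm}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\zp}{\mathbb Z_p}\newcommand{\qp}{\mathbb Q_p}
\newcommand{\fp}{\mathbb F_p}\newcommand{\La}{\Lambda}
\newcommand{\T}{\mathcal T}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\A}{\mathbf A}
\newcommand{\fl}{\mathfrak l}\newcommand{\fq}{\mathfrak q}
\newcommand{\fP}{\mathfrak p}\newcommand{\fc}{\mathfrak c}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Frob}}\newcommand{\ad}{\mathrm{ad}^0}

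\begin{document}
\title[The main conjecture over metabelian towers]{The noncommutative main
conjecture for elliptic curves over metabelian towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $E$ be an elliptic curve over a number field $k$ with good ordinary
reduction above an odd prime $p$. Let $k_\infty$ be a pro-$p$ $p$-adic Lie
extension of $k$ containing the cyclotomic $\zp$-extension $k_{cyc}$. Put
$G=G(k_\infty/k)$, $H=G(k_\infty/k_{cyc})$, $\Gamma=G/H$, and let $\T$ consist
of the elements of the Iwasawa algebra $\La(G)$ with non-zero image in
$\fp[[\Gamma]]$. Venjakob \cite{V} attached a characteristic element in
$\La(G)_\T^\times$ to every $\La(G)$-module which is finitely generated over
$\La(H)$; that $\T$ is always an Ore set was shown in \cite{CFKSV}. When the
cyclotomic $\mu$-invariant vanishes, his main conjecture \cite[Conj.~8.1]{V}
makes two assertions. A single element of $\La(G)_\T^\times$ should interpolate
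the values $L(E,\rho,1)$ for all Artin representations $\rho$ of $G$, and it
should be a characteristic element of the dual Selmer group $X(k_\infty)$. The
interpolation formula was made precise in \cite{CFKSV}.

The analogous conjecture for totally real fields with $\mu=0$ is a theorem of
Ritter and Weiss \cite{RW} and Kakde \cite{Kak}. Bouganis and Venjakob \cite{BV}
treated the division tower of a CM curve, whose Galois group is virtually
abelian. In the false Tate curve case Kato \cite{K2} translated the first
assertion into congruences between abelian $p$-adic $L$-functions. These have
been tested numerically \cite{DD1} and proved in weakened forms \cite{Bo,DW}.
The second assertion contains the main conjecture for non-self-dual twists of
$E$ over fields of unbounded degree, for which no Euler system is known. We know
of no earlier proof of the conjecture for a non-CM curve over a number field
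and a group with non-abelian Lie algebra. In this paper we prove it for a family
of such groups of arbitrary dimension, including the group of
$\Q(\mu_{p^\infty},p^{1/p^\infty})$ over $\Q(\mu_p)$.

Throughout we assume the following.
\begin{itemize}
\item[(H1)] $E$ is a semistable curve over $\Q$ with conductor $N$ and minimal
discriminant $\Delta_E$. The prime $p\ge7$ does not divide
$N\prod_{q\mid N}\mathrm{ord}_q\Delta_E$, we have $a_p\not\equiv0,\pm1\bmod p$,
and $G_\Q\to\mathrm{Aut}(T_pE)$ is surjective.
\item[(H2)] $k$ is either $\Q(\mu_p)$ or an imaginary quadratic field of
discriminant prime to $Np$, and the root number of $E$ over $k$ is $+1$.
\end{itemize}
For a given semistable curve, (H1) holds for a set of primes of density one.
Over $\Q(\mu_p)$ the root number is $(\frac{-N}p)$.

Let $\alpha$ be the unit root of $X^2-a_pX+p$, and let $\Omega_\pm$ be the
N\'eron periods of $E$. Consider an Artin representation $\rho$ of $G_\Q$ with
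conductor $\mathfrak f$ prime to $N$, root number $W(\rho)$ and signature
$(d^+,d^-)$. With $P(\rho,X)=\det(1-\Fr_pX\mid\rho^{I_p})$ we put, following
\cite{CFKSV},
\[
L^*(\rho)=\frac{i^{d^-}W(\rho^\vee)\sqrt{\mathfrak f}}
{\alpha^{\mathrm{ord}_p\mathfrak f}}\,
P(\rho,\alpha^{-1})P(\rho^\vee,\alpha^{-1})\,
\frac{L(E,\rho,1)}{\Omega_+^{d^+}\Omega_-^{d^-}} .
\]
For an Artin representation of another number field, $L^*$ is defined by
inducing to $\Q$. Our last hypothesis is the classical main conjecture over $k$,
with $\mu=0$.
\begin{itemize}
\item[(H3)] $X(k_{cyc})$ is finitely generated over $\zp$, and its
characteristic ideal is generated by the element of $\La(\Gamma)$ whose value at
each character $\chi$ of finite order is $L^*(\chi)$.
\end{itemize}
We say that $k_\infty$ is \emph{of free type} if it lies in a Galois extension
$M$ of $k$ such that $G(M/k_{cyc})$ is abelian and is a free
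$\La(\Gamma)$-module of finite rank.

\begin{bthm}[Theorem \ref{main}]
Assume {\rm(H1)--(H3)}, and let $k_\infty/k$ be a $p$-adic Lie extension of free
type with $G$ torsion free. Then there is $\cL_E\in\La(G)_\T^\times$ such that
\begin{enumerate}
\item $\cL_E(\rho)=L^*(\rho)$ for every Artin representation $\rho$ of $G$;
\item $\cL_E$ is a characteristic element of $X(k_\infty)$.
\end{enumerate}
\end{bthm}

There is no restriction on the $\lambda$-invariant. The false Tate curve
extension $\Q(\mu_{p^\infty},p^{1/p^\infty})$ is of free type for every $p$, so
for it the noncommutative conjecture is reduced to the cyclotomic one, which it
contains. For a fixed curve and a fixed imaginary quadratic field, (H3) is known
for all but finitely many ordinary primes. The theorem is then unconditional for
a set of primes of density one, and it covers all torsion free pro-$p$ Lie
extensions which are abelian over $k_{cyc}$ and unramified outside $p$
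(Corollary \ref{uncond}). It also gives the $p$-part of the Birch and
Swinnerton-Dyer formula in rank zero at every layer (Corollary \ref{bsd}).

Most of the work goes into a commutative statement. Let $k_n$ be the $n$-th
layer of $k_{cyc}$ and let $\tilde k_n$ be the compositum of all
$\zp$-extensions of $k_n$.

\begin{bthm}[Theorem \ref{abelian}]
Assume {\rm(H1)--(H3)}. For every $n$, the $p$-adic $L$-function of $E$ for
$\tilde k_n/k_n$, normalised by the N\'eron periods, is integral and generates
the characteristic ideal of $X(\tilde k_n)$.
\end{bthm}

Over an imaginary quadratic field in which $p$ splits, such results are due to
Skinner and Urban \cite{SU}; see also \cite{BCS}. Over larger CM fields Wan
\cite{Wa} obtains lower bounds for Selmer groups when $p$ is unramified and
split. Here $p$ is wildly ramified, and we need an upper bound.

We obtain it from the anticyclotomic Euler system of Bertolini and Darmon
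\cite{BD}, in Nekov\'a\v r's form \cite{Ne}, applied over many real abelian
extensions. Van Order \cite{VO} proposed to reach the cyclotomic direction by
such base changes, and Darmon and Tian \cite{DT} used Heegner points in Kummer
towers. The difficulty is that base change only sees the product over all powers
$\psi^t$ of a real character. Thus it cannot distinguish a power series in $T$
from its transform under $1+T\mapsto(1+T)^a$. We remove this ambiguity by
adding tame variables at well chosen primes and passing to a limit, after which
the algebraic and the analytic function have the same explicit leading form.
This step borrows from Kurihara's numbers \cite{Ku}, the core vertices of Mazur
and Rubin \cite{MR}, Taylor--Wiles patching, and the horizontal $p$-adic
$L$-functions of \cite{KN}. The same primes control an adjoint Selmer group,
which yields the integrality. Finally, we show that for extensions of free type
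the congruences required by the strategy of Burns and Kato \cite{Bu} follow
from the Artin formalism.

We do not treat the $GL_2$-case, the case of root number $-1$, or extensions
ramified outside $p$, such as Kummer towers with an arbitrary radicand.

\medskip
\textsc{General Notation and Conventions}
\begin{enumerate}
\item We identify $\mathbb C$ with $\overline{\Q}_p$ and normalise the valuation
by $v(p)=1$. By $\cO$ we denote the ring of integers of a finite extension of
$\qp$, and by $c$ complex conjugation.
\item $\La(U)=\zp[[U]]$. We write $a\doteq b$ if $a=ub$ for a unit $u$ of the
relevant ring, in which $p$ is never inverted.
\item Elements of $K_1$ are evaluated at $\rho$ through $\det\circ\rho$, as in
\cite{CFKSV}. In \cite{V} the contragredient is used. By \eqref{fe} below this
only multiplies $\cL_E$ by an element of $G$.
\end{enumerate}

\section{The abelian theory -- a review}

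\subsection{Selmer groups}
The fields in this subsection lie in a pro-$p$ Galois extension of $k$ which is
unramified above $N$. Let $L$ be such a field and $I$ a finite set of primes not
dividing $Np$; the primes above $I$ are also said to belong to $I$. Let $V$ be
$E[p^\infty]$ or $E[p^e]\otimes\cO(\chi)$, where $\chi:G_L\to(\cO/p^e)^\times$
has $p$-power order and is unramified above $N$. At a place above $p$ let $V^+$
be the kernel of reduction and $V^-=V/V^+$. The group
$\Sel^I(L,V)\subseteq H^1(L,V)$ consists of the classes which are unramified
outside $p$ and $I$, and which vanish in $H^1(L_v,V^-)$ for $v\mid p$. Let
$X^I(L)$ be the Pontryagin dual of $\Sel^I(L,E[p^\infty])$.

By (H1) we have $E(L)[p]=0$ and $H^0(L_v,E[p]^-)=0$ for $v\mid p$, and the
inertia invariants of $E[p^\infty]$ at places above $N$ are divisible. It
follows that $X(L)=X^\emptyset(L)$ is dual to the classical Selmer group. It
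also follows, by inflation and restriction, that control is exact. If $L'/L$ is
Galois with group $U$ and unramified outside $p$ and $I$, and $\chi$ factors
through $U$, then
\begin{equation}\label{control}
X^I(L')_U=X^I(L),\qquad
\Sel^I(L,E[p^e]\otimes\cO(\chi))=\Hom_U(X^I(L'),(\cO/p^e)(\chi)).
\end{equation}

\begin{prop}\label{alg}
Let $K=k_n$, and let $L\supseteq k_{cyc}$ be Galois over $K$ with group $U$ and
unramified outside $p$ and $I$. Put $U'=G(L/k_{cyc})$ and let $\gamma\in U$ lift
a generator of $U/U'$.
\begin{enumerate}
\item $X^I(L)$ is the cokernel of a square matrix $\gamma-B$, where $B$ has
entries in $\La(U')$.
\item Let $U$ be abelian and put $\xi^I_{L/K}=\det(\gamma-B)$. If
$\fl\notin I$ does not divide $Np$ and has Frobenius $\sigma_\fl\in U$, then
$\xi^{I\cup\{\fl\}}_{L/K}\doteq(\sigma_\fl^2-a_\fl\sigma_\fl+N\fl)\,\xi^I_{L/K}$.
\end{enumerate}
\end{prop}

\begin{proof}
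If $U'$ is finite, $X^I(L)$ is finitely generated over $\zp$ by (H3) and
\eqref{control}. Greenberg \cite[Prop.~3.1.1]{Gr} shows that such a module is
projective over $\zp[U']$, provided that $E(L)[p]=0$, that the reduction above
$p$ is not anomalous, and that $I$ contains the ramified primes not above $p$.
Passing to the limit, $X^I(L)$ is always free of finite rank over $\La(U')$.
Taking for $B$ the matrix of $\gamma$ gives (1).

Localisation at $\fl$ is surjective \cite[Prop.~2.1]{GV}. Hence
$X^{I\cup\{\fl\}}(L)$ is an extension of $X^I(L)$ by the cokernel of
$\sigma_\fl-\Fr_\fl$ on $\La(U)\otimes T_pE$. Comparing Fitting ideals gives (2).
\end{proof}

\subsection{$p$-adic $L$-functions}

\begin{prop}\label{an}
Let $K=k_n$. There is an integer $\delta$, depending only on $E$, $p$ and $K$,
with the following property. For all $I$ and all abelian $L/K$ as in Proposition
\ref{alg}, there is a unique $\cL^I_{L/K}\in p^{-\delta}\La(U)$ such that
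\[
\chi(\cL^I_{L/K})=L^*(\chi)\prod_{\fl\in I,\ \chi\text{ unramified at }\fl}
\bigl(a_\fl-\chi(\fl)-\chi(\fl)^{-1}\bigr)
\]
for all characters $\chi$ of $U$ of finite order. This element is integral if
$L$ is abelian over $\Q$ and $I$ consists of the primes above a set of rational
primes which split completely in $K$.
\end{prop}

\begin{proof}
These are the $p$-stabilised elements of Mazur and Tate \cite{MT} for the base
change of $E$ to $K$. Over an arbitrary number field they were constructed by
Haran \cite{Ha}; see also \cite{Hi,De}. Their coefficients are
$\zp$-combinations of the periods, over integral Borel--Moore cycles, of one
compactly supported Hecke eigenclass of degree $[K:\Q]/2$ and level $N$. The
eigenspace is a line defined over $\Q$, so all these periods lie in one cyclic
subgroup of $\mathbb C$. This gives elements of $C\cdot\La(U)$ with the required
values, for a constant $C$ independent of $I$ and $L$.

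In the situation of the last assertion, the element is, by multiplicativity of
$L^*$, a product of norms of Mazur--Tate elements over $\Q$. These are integral
because $E[p]$ is irreducible and $p$ does not divide the Manin constant. For
$L=k_{cyc}$ and $I=\emptyset$ the element is non-zero by (H3), so $C\in\qp$.
\end{proof}

Since the root number of $E$ is unchanged in Galois extensions of odd degree,
the functional equation for these characters reads
\begin{equation}\label{fe}
L^*(\chi)=\chi(N\cO_K)\,L^*(\chi^{-1}).
\end{equation}

\section{Compatible families and $K_1$}

Let $\mathcal W=\La(\Gamma)^r\rtimes\Gamma$ and
$U_n=\La(\Gamma)^r\rtimes\Gamma^{p^n}$. Put $\Delta_n=\Gamma/\Gamma^{p^n}$ and
\[
A_n=U_n^{ab}=\zp[\Delta_n]^r\times\Gamma^{p^n},\qquad
B_n=\mathrm{im}(A_n\to A_{n-1})=\zp[\Delta_{n-1}]^r\times\Gamma^{p^n}.
\]
We call a family $u_n\in\La(A_n)$, $n\ge0$, \emph{compatible} if each $u_n$ is
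$\Delta_n$-invariant and, for $n\ge1$, its image in $\La(B_n)$ is the norm of
$u_{n-1}$. For an $a\times a$ matrix $\Theta$ over $\La(\mathcal W)$, let
$\det_n\Theta\in\La(A_n)$ be its determinant on
$\La(A_n)\otimes_{\La(U_n)}\La(\mathcal W)^a$. Then
\begin{equation}\label{ind}
\chi({\det}_n\Theta)=\det\bigl((\Ind_{U_n}^{\mathcal W}\chi)(\Theta)\bigr),
\end{equation}
so these determinants form a compatible family. For the false Tate curve group
the converse requires Kato's congruences \cite{K2}. For $\mathcal W$ it does not.

\begin{thm}\label{K1}
Every compatible family of units is of the form $(\det_nu)_n$ with
$u\in\La(\mathcal W)^\times$.
\end{thm}

\begin{proof}
Fix $n\ge1$, write $\Delta=\Delta_n$, and let $J$ be the kernel of
$\La(A_n)\to\La(B_n)$. We claim that the Tate cohomology group
$\hat H^0(\Delta,1+J)$ vanishes. The powers of the augmentation ideal induce a
complete filtration of $1+J$, with graded pieces
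\[
J^{(i)}=\ker(\Sym^iA_n\to\Sym^iB_n),\qquad i\ge1 .
\]
So it suffices to show that $\hat H^0(\Delta,J^{(i)})=0$.

Both symmetric powers are permutation modules on the monomials in the obvious
bases. A permutation module has trivial $\hat H^{-1}$, and its $\hat H^0$ is the
sum, over the orbits, of cyclic groups having the orders of the stabilisers. A
monomial in $\Sym^iA_n$ with non-trivial stabiliser is fixed by the subgroup of
order $p$. Its exponents are therefore constant on the fibres of the map between
the two bases, and it is determined by its image. Hence the orbits of such
monomials map bijectively onto distinct orbits. Thus
$\hat H^0(\Delta,\Sym^iA_n)\to\hat H^0(\Delta,\Sym^iB_n)$ is injective, and the
claim follows.

Now let $(u_n)$ be given, and start with any lift of $u_0$ to
$\La(\mathcal W)^\times$. Suppose that $u'$ satisfies $\det_iu'=u_i$ for $i<n$.
Then $u_n/\det_nu'$ is an invariant element of $1+J$, so it equals
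$\prod_{\sigma\in\Delta}\sigma(y)$ with $y\in1+J$. Let $\tilde y\in\La(U_n)$ lift
$y$. It has image $1$ in $\La(\mathcal W/[U_{n-1},U_{n-1}])$, and $\det_n\tilde y$
is the above product. So $\det_i(u'\tilde y)=u_i$ for $i\le n$. The successive
corrections tend to $1$, and we obtain $u$ in the limit.
\end{proof}

\section{Auxiliary primes}\label{aux}

Until Theorem \ref{abelian} we fix $n$ and write $K=k_n$, $\tilde K=\tilde k_n$
and $A=G(\tilde K/K)$. Let $F$ be the maximal real subfield of $K$, of degree
$d$. Since Leopoldt's conjecture holds for $K$, complex conjugation decomposes
$A$ into $A^+\cong G(k_{cyc}/K)$ and $A^-\cong\zp^d$.

Choose a finite set $S$ of odd primes, containing $p$, such that the primes
above $S$ generate the class group of $K$. Let $\Omega$ be generated over $K$ by
all $p$-power roots of all $S$-units. The group $G(\Omega/K(\mu_{p^\infty}))$ is
a sum of copies of $\zp(1)$, so $\Omega\cap\tilde K$ is finite over $k_{cyc}$.
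The extension $\Omega\tilde K/K$ is unramified above $2$, so it does not contain
$2^{1/p}$. Finally, $SL_2(\zp)$ has no non-trivial solvable quotient. We can
therefore fix $\tau\in G_\Omega$ which is non-trivial on $\tilde K$, moves
$2^{1/p}$, and acts on $T_pE$ by
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

Let $\Omega_j$ be generated by the $p^j$-th roots of the $S$-units, by $2^{1/p}$,
by $E[p^j]$ and by the fixed field of $A^{p^j}$ in $\tilde K$. It is Galois over
$\Q$. Let $\mathcal P_j$ be the set of primes $\ell\notin S$, prime to $2ND_k$,
whose Frobenius on $\Omega_j$ is $\tau$ for a suitable place, which we fix. Such
a prime splits completely in $K$ and satisfies $\ell\equiv1$ and
$a_\ell\equiv2\bmod p^j$.

Let $\mathcal M$ be the set of the following $\fp[G_\Q]$-modules: the
$E[p]\otimes\eta$ for characters $\eta$ of $G(k/\Q)$, the $\ad E[p]\otimes\eta$
for even such $\eta$, and their duals $M^*=\Hom(M,\mu_p)$. They are absolutely
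irreducible. The only self-dual ones are the two $E[p]\otimes\eta$ with
$\eta^2=1$.

We define a Selmer group $S(M)\subseteq H^1(\Q,M)$, using unramified classes
away from $p$. For the modules of the first two kinds let $M^+$ be the line
$E[p]^+\otimes\eta$, respectively $\Hom(E[p]^-,E[p]^+)\otimes\eta$, and use at
$p$ the kernel of
\[
H^1(\qp,M)\longrightarrow H^1(\Q_{p,cyc},M/M^+).
\]
For the duals use the orthogonal complement; for $E[p]\otimes\eta$ the two
definitions agree. As $\alpha^2\not\equiv1\bmod p$ we have $H^2(\qp,M^+)=0$. So
the image of $H^1(\qp,M^+)$ has dimension $1+h^0(M)-h^0(M/M^+)$, and the above
kernel has dimension $1+h^0(M)$. Since $\dim M^{c=1}=1$, the Greenberg--Wiles
formula gives $\dim S(M)=\dim S(M^*)$.

Each $M/(\tau-1)M$ is a line, which we identify with $\fp$. For
$\ell\in\mathcal P_j$ the space $H^1(\Q_\ell,M)$ is the direct sum of the
unramified line and the \emph{transverse} line, and each is orthogonal to its
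counterpart for $M^*$ \cite[\S\S1.2--1.3]{MR}. The transverse line is the kernel
of restriction to any non-trivial totally ramified cyclic $p$-extension. It does
not depend on the extension, because $M^{\tau=1}\subseteq(\tau-1)M$. Let
$\mathrm u_\ell$ be the unramified coordinate, given by evaluation at Frobenius.
Normalise the transverse coordinate $\mathrm t_\ell$ so that the local pairing is
$\mathrm u_\ell(x)\mathrm t_\ell(x^*)+\mathrm t_\ell(x)\mathrm u_\ell(x^*)$. For
finite $Q\subset\mathcal P_j$ we define $S_Q(M)$ by imposing the transverse
condition at $Q$. Again $\dim S_Q(M)=\dim S_Q(M^*)$.

\begin{prop}\label{core}
There are non-empty sets $Q_j\subset\mathcal P_j$, of cardinality bounded
independently of $j$, such that $S_{Q_j}(M)=0$ for all $M\in\mathcal M$.
\end{prop}

\begin{proof}
The group $G(\Omega_j/\Q)$ has the normal subgroup $SL_2(\Z/p^j)$. Since $p\ge7$,
this subgroup has trivial $H^0$ and $H^1$ with coefficients in $M$. So
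restriction to $\Omega_j$ is injective on $H^1(\Q,M)$. Given finitely many
linearly independent classes for each $M$, Chebotarev's theorem then provides
infinitely many $\ell\in\mathcal P_j$ at which all their coordinates
$\mathrm u_\ell$ take prescribed values.

We start from $Q=\emptyset$, add primes, and write $r(M)=\dim S_Q(M)$. If the
condition at a new prime $\ell$ is dropped for $M$ and $M^*$, the images of the
two resulting groups in local cohomology are orthogonal complements. This gives
three rules.
\begin{enumerate}
\item[(a)] Adding $\ell$ changes $r(M)$ by at most one. It lowers $r(M)$ if
$\mathrm u_\ell$ is non-zero on both $S_Q(M)$ and $S_Q(M^*)$. It preserves $r(M)$
if $\mathrm u_\ell$ is non-zero on exactly one of them.
\item[(b)] If $M=M^*$, the local pairing is symmetric and the image is one of the
two isotropic lines. So $r(M)$ falls by one if $\mathrm u_\ell$ is non-zero on
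$S_Q(M)$, and rises by one otherwise.
\item[(c)] If $r(M)=0$, there is a unique class $x_\ell$ which satisfies the
conditions away from $\ell$ and has $\mathrm t_\ell(x_\ell)=1$. There is a similar
class $x^*_\ell$ for $M^*$.
\end{enumerate}

First we make $r(M)$ positive for every $M\ne M^*$, by a variant of a trick from
\cite{KLR}. Suppose that $r(M)=0$, and put $d_\ell=\mathrm u_\ell(x_\ell)$. Choose
$\ell_1,\dots,\ell_{p+1}$ successively so that
\[
\mathrm u_{\ell_b}(x_{\ell_a})=d_{\ell_a},\qquad
\mathrm u_{\ell_b}(x^*_{\ell_a})=-d_{\ell_a}\qquad(a<b).
\]
For each other pair $\{M',M'^*\}$ with $r(M')>0$, we also require one fixed
non-zero Selmer class to vanish at all these primes. The reciprocity law gives
$\mathrm u_{\ell_a}(x_{\ell_b})=d_{\ell_a}$. There are $a<b$ with
$d_{\ell_a}=d_{\ell_b}$, and then $x_{\ell_a}-x_{\ell_b}$ is non-zero and
transverse at $\ell_a$ and $\ell_b$. Adding these two primes makes $r(M)$
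positive and keeps the other positive dimensions positive.

The two self-dual modules have dimensions of equal parity. For $Q=\emptyset$
this follows from (H2), the Cassels--Tate pairing and the $p$-parity theorem over
$\Q$ \cite{DD2}, and (b) preserves it. Let $t\ge1$ be the least integer of that
parity which is at least every $r(M)$. We add $t$ further primes. For $M\ne M^*$
we use (a) to lower $r(M)$ to one, to keep it there, and to make it zero at the
last step. For $M=M^*$ we lower $r(M)$ whenever it is positive; by (b) it ends
at zero. The number of primes used is bounded in terms of $\#\mathcal M$ and the
$\dim S(M)$.
\end{proof}

\section{Tame variables}

Passing to a subsequence of the $j$, we assume that $\#Q_j$ is constant. Label
the primes of $K$ above $Q_j$ as $\fl_{\pm1},\dots,\fl_{\pm m}$, with
$\fl_{-i}=c\fl_i$. For $\ell\in Q_j$ choose a surjection
$\Z_\ell^\times\to\Z/p^j$. At each $\fl\mid\ell$ it kills the $S$-units. By class
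field theory it therefore defines characters
\[
\lambda_\ell:G_\Q\to\Z/p^j,\qquad \lambda_\fl:G_K\to\Z/p^j,
\qquad \lambda_\ell|_{G_K}=\sum_{\fl\mid\ell}\lambda_\fl .
\]
Each is totally ramified at the indicated prime, unramified elsewhere, and split
above $S$. Put $\lambda_{Q_j}=\sum_\ell\lambda_\ell$. Since $\tau$ moves
$2^{1/p}$, each $\lambda_\ell(\Fr_2)$ is a unit. We scale the surjections so that
$\lambda_{Q_j}(\Fr_2)=1$.

Let $\A=A\times\zp^{2m}$, with basis $e_{\pm i}$ of the second factor and
$ce_i=e_{-i}$. The $\lambda_{\fl_i}$ define a surjection of $G_K$ onto
$\A_j=A\times(\Z/p^j)^{2m}$. For a set $I$ of indices, Propositions \ref{an} and
\ref{alg} give an analytic element $f^I_j$ and an algebraic element $g^I_j$ for
the quotient $A\times(\Z/p^j)^I$ and the primes $\fl_i$, $i\in I$. We lift them
to $p^{-\delta}\La(A\times\zp^I)$ and $\La(A\times\zp^I)$. By compactness, after
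passing to a subsequence, the lifts converge to elements $f^I$ and $g^I$. We may
also assume that Frobenius elements at the $\fl_i$ converge to elements
$\sigma_i\in\A$. The image of $\sigma_i$ in $A$ is conjugate to that of $\tau$,
so it is non-trivial.

Put $Z_i=e_i-1$. Since $\ell\to1$ and $a_\ell\to2$, we have
\begin{equation}\label{euler}
f^I|_{Z_i=0}\doteq(\sigma_i-1)^2f^{I\setminus\{i\}},\qquad
g^I|_{Z_i=0}\doteq(\sigma_i-1)^2g^{I\setminus\{i\}}\qquad(i\in I).
\end{equation}
We omit $I$ when it consists of all $2m$ indices.

Let $\kappa:G_\Q\twoheadrightarrow\zp$ cut out $\Q_{cyc}$, and let $\gamma\in A^+$
satisfy $\kappa(\gamma)=p^n$. We map $\La(\A)$ onto $\zp[[T,x,w]]$, where
$w=(y_1,\dots,y_m,z_1,\dots,z_d)$, by
\[
\gamma\mapsto1+T,\qquad e_{\pm i}\mapsto(1+x)(1+y_i)^{\pm1},
\]
sending a basis of $A^-$ to the $1+z_i$. A point $w$ of the open unit polydisc is
the same as an \emph{anticyclotomic} character $\chi$ of $\A$, that is, one with
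$\chi\circ c=\chi^{-1}$. The variables $T$ and $x$ describe characters which come
from $\Q$.

\begin{prop}\label{lead}
Let $\mathfrak a$ be the augmentation ideal of $\La(\A)[1/p]$.
\begin{enumerate}
\item Modulo $\mathfrak a^{2m+1}$, both $f$ and $g$ lie in $\zp^\times\prod_iZ_i$.
\item $f(T,x,0)\doteq g(T,x,0)$ in $\zp[[T,x]]$.
\item Inverting both $1+T$ and $1+x$ multiplies $f(T,x,w)$ by a unit.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (3) follows from \eqref{fe} and $L^*(\chi\circ c)=L^*(\chi)$.

For (2), let $L_j$ be the field cut out by $\lambda_{Q_j}$. We work in
$\zp[[T]][G(L_j/\Q)]$, where $f_j$ is integral and $g_j$ is a distinguished
polynomial in $T$. Kato's theorem \cite[Thm.~17.4]{K1} says that, for a newform
with good ordinary reduction, the characteristic ideal of the dual Selmer group
over $\Q(\mu_{p^\infty})$ divides the $p$-adic $L$-function after inverting $p$.
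A non-trivial character $\psi$ of $G(L_j/\Q)$ is ramified at every prime of $Q_j$.
So Kato's theorem for the twists of $E$ shows that $\psi(g_j)$ divides $\psi(f_j)$.

At the trivial character, $f_j$ is congruent modulo $p^j$ to a unit multiple of
$g_j$, by (H3) and the two formulas for the Euler factors. Hence we can add to
$f_j$ a multiple of the norm element $((1+x)^{p^j}-1)/x$ so that this congruence
becomes an equality. The remainder of the resulting element on division by $g_j$
vanishes at every $\psi$, so it is zero. The quotient is a unit, because it is a
unit at the trivial character. The norm element tends to zero, which proves (2).

For (1), we show by induction that $f^I$ is a scalar multiple of
$\prod_{i\in I}Z_i$ modulo $\mathfrak a^{\#I+1}$. By \eqref{euler} and the
induction hypothesis, $f^I|_{Z_i=0}\in\mathfrak a^{\#I+1}$. So every monomial of
degree at most $\#I$ in $f^I$ is divisible by each $Z_i$, as required. The same
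argument applies to $g^I$. In view of (2), it remains to show that $g(0,x,0)$
modulo $p$ vanishes to order at most $2m$.

Fix $s$ with $p^s>2m$, take $j>s$, and let $L\subset L'$ be the extensions of $K$
of degrees $p^s$ and $p^{s+1}$ in $KL_j$. A class in $\Sel^{Q_j}(L,E[p])$ becomes
unramified over $L'$ at the $2m$ primes above $Q_j$. At each of them the
unramified classes form a line. Consider the subgroup of classes which become
trivial at all these primes. Its invariants under the $p$-group $G(L/k)$ descend
to $\bigoplus_\eta S_{Q_j}(E[p]\otimes\eta)=0$, so the subgroup is zero. Therefore
\begin{equation}\label{gens}
\dim\Sel^{Q_j}(L,E[p])\le2m .
\end{equation}
By \eqref{control} the dual of this space is the cokernel of a square matrix over
$\fp[x]/(x^{p^s})$ with determinant $g_j(0,x,0)$. Its elementary divisors give
the required bound.
\end{proof}

Let $\mathcal B$ be the infinite set of $b\in\zp^\times$ with
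$v(b\kappa(\Fr_2)+p^n)\le n$. For $b\in\mathcal B$ let $f_b(x,w)$ and $g_b(x,w)$ be
obtained by putting $1+T=(1+x)^b$. Our aim is to prove that $f_b\doteq g_b$.

\section{Toric periods}\label{toric}

Fix $b\in\mathcal B$ and $s\ge1$, and let $j>n+s$. The character
$b\kappa+p^n\lambda_{Q_j}$ modulo $p^{n+s}$ cuts out a real cyclic field. Let
$F'$ and $K'$ be its composita with the maximal real subfield $k^+$ of $k$ and
with $k$. Then $K'/K$ is cyclic of degree $p^s$. Its characters $\psi_\zeta$, for
$\zeta^{p^s}=1$, are the points $1+x=\zeta$, $1+T=\zeta^b$, $w=0$. The extension
$F'/F$ is totally ramified at the $m$ primes above $Q_j$. The field $F'$ is
totally ramified over $\Q$ at $p$, and its completion at the prime $\fP$ above
$p$ lies in $k^+\Q_{p,cyc}$. In particular the cyclotomic character modulo $p$ is
non-trivial on the inertia group at $\fP$. In this section the constants implied
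by $O(\cdot)$ are independent of $s$ and $j$.

\subsection{Waldspurger's formula}
By (H2) there is a totally definite quaternion algebra $B$ over $F'$ whose finite
ramified primes are the divisors of $N$ which are inert in $K'$. Fix an embedding
of $K'$ into $B$ and an Eichler order $R$ of discriminant $N$. On the finite set
$\mathcal C=B^\times\backslash\hat B^\times/\hat F'^\times\hat R^\times$ there is a
Hecke eigenfunction $\phi$ belonging to $E$, unique up to a scalar. We take it
$\Z$-valued and not divisible by $p$. Put
$\langle\phi_1,\phi_2\rangle=\sum_{a\in\mathcal C}\phi_1(a)\phi_2(a)/w_a$, where
$w_a$ is the order of the stabiliser in $B^\times/F'^\times$.

Let $\fc$ be the product of the primes of $F'$ above $Q_j$, and put
$\mathcal G_\nu=\hat K'^\times/K'^\times\hat F'^\times\hat\cO_{\fc\fP^\nu}^\times$.
Choose Gross points $x_\nu\in\hat B^\times$ of conductor $\fc\fP^\nu$ which follow
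a path in the tree at $\fP$. By the Hecke relation at $\fP$, the elements
\[
\alpha^{-\nu}\sum_{\sigma\in\mathcal G_\nu}
\bigl(\phi(\sigma x_\nu)-\alpha^{-1}\phi(\sigma x_{\nu-1})\bigr)\sigma
\]
define an element $\theta_j\in\La(\varprojlim\mathcal G_\nu)$. For a character
$\chi$ of exact conductor $\fc\fP^\nu$ with $\nu\ge1$ we have
$\theta_j(\chi)=\alpha^{-\nu}P_\chi$, where
$P_\chi=\sum_\sigma\chi(\sigma)\phi(\sigma x_\nu)$.

Put $d'=[F':\Q]$. The explicit Waldspurger formula
\cite[Thm.~1.10 and Prop.~2.1]{CST}, combined with the functional equation of the
symmetric square, states that
\[
\frac{P_\chi P_{\chi^{-1}}}{\langle\phi,\phi\rangle}
=2^a\,\frac{\sqrt{|D_{K'}|}\;N(\fc\fP^\nu)\,L(E/K',\chi,1)}
{\pi^{d'}\sqrt{D_{F'}}\;L(\Sym^2E/F',1)} ,
\]
with an integer $a$ independent of $\chi$ and $\nu$. The representation of $G_\Q$
induced by $\chi$ is orthogonal, so its root number is $1$. Hence, for all these
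$\chi$,
\begin{equation}\label{wald}
L^*(\chi)=\varepsilon_j\,\theta_j(\chi)\theta_j(\chi^{-1}),\qquad
\varepsilon_j\doteq\frac{\pi^{d'}\sqrt{D_{F'}}\;L(\Sym^2E/F',1)}
{|\Omega_+\Omega_-|^{d'}\,\langle\phi,\phi\rangle}.
\end{equation}
The last quotient is a non-zero rational number \cite{St}. We shall bound
$v(\varepsilon_j)$ from below.

\subsection{The symmetric square}
The integrality theorem of \cite{RSV} excludes tame characters which are trivial
modulo $p$. We therefore prove what we need, by the method of Shimura \cite{Sh}.
We write $\mathfrak g$ for the Gauss sum.

\begin{lem}\label{sym}
Let $\psi$ be an even primitive Dirichlet character whose conductor $C$ is
divisible by $p$ and prime to $2N$. Assume that $\psi^2$ is ramified at a prime
other than $p$. Then
\[
(1-\psi(2)^2)\,\pi\,\mathfrak g(\bar\psi)\,L(\Sym^2E,\psi,1)/(\Omega_+\Omega_-)
\]
is $p$-integral.
\end{lem}

\begin{proof}
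Let $f_E$ be the newform of $E$, put $D=4NC^2$, and let $(\,,)_D$ be the
unnormalised Petersson product of level $D$. Consider the forms of weights $1/2$
and $3/2$ given by
\[
\vartheta_\psi=\sum_{a\ge1}\psi(a)q^{a^2},\qquad
\mathcal E=L_D(2u+2,\psi^2)\sum_{\beta\in\Gamma_\infty\backslash\Gamma_0(D)}
\frac{\psi(d_\beta)\,\mathrm{Im}(\beta z)^{u/2}}{j(\beta,z)^3}\Big|_{u=-1}.
\]
Unfolding gives $2(f_E,\vartheta_\psi\mathcal E)_D=e_2L(\Sym^2E,\psi,1)$, where
$e_2=1-\psi(2)^2$ for odd $N$ and $e_2=1$ for even $N$. Up to roots of unity, the
Fricke involution of level $D$ sends $f_E$, $\vartheta_\psi$ and $\mathcal E$ to
\[
4C^2f_E(4C^2z),\qquad N^{1/4}C^{-1/2}\mathfrak g(\psi)\vartheta_{\bar\psi}(Nz),
\qquad 2^{3/2}\pi D^{-1/4}\mathcal E^* .
\]
By \cite[Prop.~1]{Sh},
\[
\mathcal E^*=L_D(-1,\psi^2)+\sum_{a\ge1}b_aL_D(0,\psi\epsilon_a)q^a,
\]
where $\epsilon_a$ is the character of $\Q(\sqrt{-aD})$ and the $b_a$ are algebraic
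integers. These Dirichlet $L$-values are $p$-integral, because no conductor which
occurs is a power of $p$. So $h=\vartheta_{\bar\psi}(Nz)\mathcal E^*$ is a form of
weight two on $\Gamma_0(D)$ with $p$-integral $q$-expansion.

Let $h'$ be the direct image of $h$, viewed as a differential, under the map
$X_0(D)\to X_0(Np)$, $z\mapsto4C^2z/p$. This operation is a power of $U_p$ followed
by a direct image involving only primes other than $p$. So $h'$ is $p$-integral,
by the $q$-expansion principle. Up to a root of unity we have shown that
\[
e_2\,\mathfrak g(\bar\psi)L(\Sym^2E,\psi,1)=4\pi\,(pf_E(pz),h')_{Np}.
\]
As $\psi(p)=0$, the same computation for $f_E(pz)$ in place of $f_E$ gives
$(f_E,h')_{Np}=0$.

The Gram matrix of $f_E$ and $pf_E(pz)$ is
$(f_E,f_E)_N\left(\begin{smallmatrix}p+1&a_p\\a_p&p+1\end{smallmatrix}\right)$.
Hence the projection of $h'$ to their span is
$t\,(a_pf_E-(p+1)pf_E(pz))$ for some scalar $t$, and
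\[
(pf_E(pz),h')_{Np}=t\,(a_p^2-(p+1)^2)(f_E,f_E)_N .
\]
The ordinary part of this projection is $t$ times a unit times the ordinary
stabilisation of $f_E$. By (H1) that form is congruent neither to an Eisenstein
series nor to a $p$-new form. So its congruence number is that of $f_E$, which has
the same valuation as the modular degree $m_E$ \cite{ARS}. Thus $tm_E$ is
$p$-integral. Finally, $\pi^2(f_E,f_E)_N/(m_E\Omega_+\Omega_-)$ is a $p$-adic unit.
\end{proof}

\subsection{The adjoint Selmer group}

\begin{lem}\label{adj}
We have $v(\langle\phi,\phi\rangle)\le(m+1)s+O(1)$.
\end{lem}

\begin{proof}
Put $W=\ad T_pE\otimes\qp/\zp$, with the submodule $W^+$ of corank one at $p$. Let
$\mathcal S(F')\subseteq H^1(F',W)$ consist of the classes which are unramified
outside $p$ and whose image in $H^1(F'_\fP,W/W^+)$ is unramified. Define
$\mathcal S(F)$ in the same way. The latter group is finite. Indeed, ordinary
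classes lie in $H^1_g=H^1_f$, and $H^1_f(F,\ad V_pE)=0$ for every non-CM elliptic
curve over a totally real field \cite[Thm.~B]{NT}.

Let $\mathbb T$ be the algebra generated by the Hecke operators at primes not
dividing $N$ on $\zp^{\mathcal C}$, localised at the maximal ideal of $\phi$. Let
$\mathfrak P$ be the kernel of the character of $\phi$. The Galois representation
over $\mathbb T$ \cite{Ca} has cyclotomic determinant, is unipotent on inertia above
$N$, and is ordinary at $\fP$. The two diagonal characters at $\fP$ are residually
distinct on inertia, so $\mathbb T$ is generated by traces. As in \cite[Ch.~1]{Wi},
the dual of $\mathfrak P/\mathfrak P^2$ therefore embeds into $\mathcal S(F')$.

The Fitting ideal of $\mathfrak P$ provides $t\in\mathbb T$ which kills
$\mathfrak P$ and has eigenvalue $\#(\mathfrak P/\mathfrak P^2)$ on $\phi$. Choose
$\phi'\in\zp^{\mathcal C}$ with $\langle\phi',\phi\rangle=1$. Then
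$t\phi'\in\zp\phi$, and $\langle t\phi',\phi\rangle$ is this eigenvalue. It follows
that $v(\langle\phi,\phi\rangle)\le v(\#\mathcal S(F'))$.

Now consider the localisation map
\[
\mathcal S(F')\longrightarrow H^1_{ur}(F'_\fP,W/W^+)\oplus
\bigoplus_{v\mid Q_j}H^1_{ur}(F'_v,W)\cong(\qp/\zp)^{m+1}.
\]
We claim that it is injective. Otherwise its kernel contains a non-zero
$G(F'/k^+)$-invariant element of order $p$, which comes from a class
$a\in H^1(k^+,W[p])$. The groups $H^0(F'_\fP,W/W^+)$ and $H^0(F'_v,W)$, for
$v\mid Q_j$, are divisible. So are the inertia invariants of $W$ above $N$. Hence
$a$ is transverse at $Q_j$, is unramified at the other primes not above $p$, and
satisfies the condition of section \ref{aux} at $p$. Proposition \ref{core} gives
$a=0$, which proves the claim.

Since $F'/F$ is totally ramified at these $m+1$ primes, $G(F'/F)$ acts trivially on
the target, and hence on $\mathcal S(F')$. So $p^s\mathcal S(F')$ is the restriction
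of its corestriction, and lies in the image of $\mathcal S(F)$. As $\mathcal S(F')$
embeds into $(\qp/\zp)^{m+1}$, the lemma follows.
\end{proof}

\begin{prop}\label{integral}
For fixed $b$ and $s$ there is a subsequence of the $j$ along which the images of
the $\theta_j$ converge to some $\theta\in\zp[[w]]$ and the $\varepsilon_j$ converge
to some $\varepsilon\in\qp$. For every anticyclotomic character $\chi$, with
corresponding point $w$,
\begin{equation}\label{prod}
\prod_{\zeta^{p^s}=1}f_b(\zeta-1,w)=\varepsilon\,\theta(\chi)\theta(\chi^{-1}).
\end{equation}
Moreover $f_b$ lies in $\zp[[x,w]]$.
\end{prop}

\begin{proof}
The number $\sqrt{D_{F'}}\,L(\Sym^2E/F',1)$ is the product of the
$\mathfrak g(\bar\psi)L(\Sym^2E,\psi,1)$ over the characters $\psi$ of $F'$. The
characters of $F$ contribute a constant, and Lemma \ref{sym} applies to the others.
For these, $\psi(2)^2\ne1$ by the definition of $\mathcal B$, and each root of unity
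occurs as $\psi(2)^2$ at most $d$ times. So the factors $1-\psi(2)^2$ have total
valuation at most $d(n+s)$. With Lemma \ref{adj} we get $v(\varepsilon_j)\ge-O(s)$.
The subsequence now exists by compactness, and $v(\varepsilon)\ge-O(s)$.

Let $\chi$ have finite order, with $\chi^{p^s}$ ramified at every $\fl_i$ and at
every prime above $p$. For large $j$, Proposition \ref{an} and multiplicativity give
$\prod_\zeta f_j(\psi_\zeta\chi)=L^*(\chi|_{G_{K'}})$. So \eqref{wald} gives
\eqref{prod} for $\chi$. These characters are Zariski dense, because the inertia
groups above $p$ have infinite image in $A^-$. This proves \eqref{prod}.

Let $\mu$ denote the least valuation of a coefficient of a power series. By
Proposition \ref{lead} no factor $f_b(\zeta-1,w)$ is the zero series: for $\zeta=1$
use the leading form, and for $\zeta\ne1$ use $f_b(x,0)\doteq x^{2m}$. Hence
$\mu(f_b(\zeta-1,w))$ is finite, and it tends to $\mu(f_b)$ as the order of $\zeta$
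grows. Applying $\mu$ to \eqref{prod}, dividing by $p^s$ and letting $s$ tend to
infinity, we obtain $\mu(f_b)\ge0$.
\end{proof}

\section{Level raising}

We keep the notation of section \ref{toric}. The next argument is that of
\cite{BD,Ne}. We include it because we need constants which are independent of $j$,
of $e$ and of the order of the character.

\begin{prop}\label{ES}
Let $\chi:\varprojlim\mathcal G_\nu\to(\cO/p^e)^\times$ be a character of $p$-power
order, let $u$ be one of its values, and put $V=E[p^e]\otimes\cO(\chi)$. Let $h$ be an
integer which kills $H^1(K'_v,V)$ for all $v\mid Q_j$. Then $\Sel^{Q_j}(K',V)$ is
killed by
\[
C\,h\,(u-1)\,\theta_j(\chi)\theta_j(\chi^{-1}),
\]
where the integer $C\ne0$ depends only on $E$, $p$, $k$ and $[F':\Q]$.
\end{prop}

\begin{proof}
Fix a prime $r\nmid2NpD_k$ which splits in $k$ and whose Frobenius is $-1$ on $E[p]$.
Then $H^1(K'_v,V)=0$ for $v\mid r$. We add a full level structure at $r$, obtaining a
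cover $\mathcal C'$ of $\mathcal C$ with trivial stabilisers. Let $K_\chi$ be the field
cut out by $\chi$. Let $\fq\nmid Npr\fc$ be a prime of $F'$ whose Frobenius on
$L=K_\chi(E[p^e])$ is $c$. It is inert in $K'$, and
$a_\fq\equiv N\fq+1\equiv0\bmod p^e$. Let $e_-$ generate $E[p^e]^{c=-1}$.

\emph{Step 1: a quotient of a Jacobian.} Interchange the invariants of $B$ at $\fq$
and at one real place. Let $Y$ be the resulting Shimura curve, with the same level
away from $\fq$ and divided by the centre, and let $J$ be its Jacobian. We use the
following consequences of the \v Cerednik--Drinfeld uniformisation
\cite[\S5]{BD}, \cite[\S1]{Ne}. Over $K'_\fq$ the curve has a regular semistable model
with rational components. Its dual graph has vertex set $\mathcal C'\times\Z/2$, and
adjacency is given by $T_\fq$. Both Frobenius and the Atkin--Lehner involution $w_\fq$
act by the same involution, which interchanges the two copies of $\mathcal C'$. The CM
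points of conductor prime to $\fq$ reduce to the vertices given by the corresponding
Gross points, compatibly with Hecke operators and with the action of the ring class
group (up to inversion, depending on conventions).

The component group $\Phi$ of $J$ at $\fq$ is the group of divisors on the graph, of
degree zero on each connected component, modulo the image of the Laplacian. So $\phi$
induces a Hecke equivariant, $w_\fq$-invariant map $\bar\phi:\Phi\to\Z/p^e$. Choose an
operator $t=T_{\mathfrak r}-N\mathfrak r-1$ which kills degrees and has a unit
eigenvalue on $\phi$; this is possible by (H1). Applying $t$ to vertices shows that
$\bar\phi$ is surjective.

Let $\mathbb V$ be the direct summand of $T_pJ$ on which $w_\fq=1$, localised at the
maximal ideal of $\bar\phi$ in the Hecke algebra away from $Nr\fq$. By the
Eichler--Shimura relation and \cite{Ca}, $\mathbb V\cong\rho'\otimes M$. Here $\rho'$ is
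a representation of rank two over the Hecke algebra and $M$ is a $\zp$-free Hecke
module. Frobenius at $\fq$ acts by $N\fq\equiv-1$ on the toric part of $\mathbb V$, and
trivially on the quotient. So $M$ is identified with the corresponding summand of the
cocharacter group of the torus, which surjects onto the corresponding summand of $\Phi$.
Thus $\bar\phi$ defines a map $M\to\Z/p^e$. Since $\rho'\otimes\Z/p^e\cong E[p^e]$ by
\cite{Ca}, we obtain a $G_{F'}$-equivariant map $\varpi:\mathbb V\to E[p^e]$. On the toric
part it is $\bar\phi\cdot e_-$, up to a unit.

\emph{Step 2: a cohomology class.} Take $\nu$ large, and let $y_\nu$ and $y_{\nu-1}$ be
the CM points corresponding to $x_\nu$ and $x_{\nu-1}$. Take the trace of
$t\,\alpha^{-\nu}(y_\nu-\alpha^{-1}y_{\nu-1})$ from the ring class field of conductor
$r\fc\fP^\nu$ to $K_\chi$. Apply the Kummer map, then $\varpi$, then corestriction. This
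gives a class $\mathfrak z\in H^1(K',V^*)$, where $V^*=E[p^e]\otimes\cO(\chi^{-1})$.

The prime $\fq$ of $K'$ splits completely in the ring class field. On inertia at $\fq$,
the Kummer class of a point takes values in the toric part and lifts the image of the
point in $\Phi$. So the value of $\mathfrak z$ on a generator of tame inertia at $\fq$ is
a unit multiple of $C'\theta_j(\chi^{\pm1})e_-$. The integer $C'$ is the degree added to
the ring class field by $r$. It divides $\#(\cO_{K'}/r)^\times$, and hence divides
$C=(r^{[K':\Q]})!$.

The class $\mathfrak z$ is unramified outside $Npr\fq\fc$. At $v\mid N$, inertia acts on
$\rho'$ unipotently and residually non-trivially. So the inertia coinvariants of
$\mathbb V$ are torsion free, and so is $H^1(I_v,\mathbb V)$. A Kummer class is torsion
on inertia, hence $\mathfrak z$ is unramified at $v$. At $\fP$, the module $\mathbb V$ is
the Tate module of an ordinary $p$-divisible group, since $T_\fP$ acts invertibly. The
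action of inertia shows that $\varpi$ maps its connected part into $E[p^e]^+$. So the
image of a Kummer class in the local cohomology of $E[p^e]^-$ is unramified, and
therefore zero by (H1). Thus $\mathfrak z$ satisfies our Selmer condition above $p$.

\emph{Step 3: reciprocity.} Let $\mathfrak s\in\Sel^{Q_j}(K',V)$ and put
$a=Ch\,\theta_j(\chi)\theta_j(\chi^{-1})$. All local pairings of $h\mathfrak s$ with
$\mathfrak z$ away from $\fq$ vanish, so the one at $\fq$ vanishes too. Given
$\beta\in G_L$, Chebotarev's theorem lets us choose $\fq$ with Frobenius $c\beta$ on a
Galois extension of $F'$ which splits $\mathfrak s$. In terms of the Weil pairing we get
\[
a\,\langle e_-,\mathfrak s(c\beta c)+\mathfrak s(\beta)\rangle=0
\qquad\text{for all }\beta\in G_L .
\]
The fields $K_\chi$ and $K'(E[p^e])$ are linearly disjoint over $K'$, because $c$ inverts
$G(K_\chi/K')$ and centralises $G(K'(\mu_{p^e})/K')$. So there is $\sigma\in G_{K'}$ which
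is trivial on $E[p^e]$ and has $\chi(\sigma)=u$. Replacing $\beta$ by
$\sigma\beta\sigma^{-1}$ gives
$a\langle e_-,u^{-1}\mathfrak s(c\beta c)+u\mathfrak s(\beta)\rangle=0$. Hence
$a(u^2-1)\langle e_-,\mathfrak s(\beta)\rangle=0$, and $u+1$ is a unit. Conjugating
$\beta$ by $SL_2(\Z/p^e)$ shows that $a(u-1)\mathfrak s$ vanishes on $G_L$. Finally
$H^1(L/K',V)=0$, because a central element acts by $-1$.
\end{proof}

\begin{cor}\label{zeros}
Let $b\in\mathcal B$, let $\zeta\ne1$ be a $p$-power root of unity, and let $w$ be a point
of the open unit polydisc over $\overline{\Q}_p$. If $g_b(\zeta-1,w)=0$, then
$f_b(\zeta^t-1,w)=0$ for some integer $t$.
\end{cor}

\begin{proof}
Let $p^s$ be the order of $\zeta$, and let $\chi:\A\to\cO^\times$ correspond to $w$, with
$\zeta\in\cO$. Let $D_i\subset\A$ be the closed subgroup generated by $e_i$ and
$\sigma_i$. If $\chi$ is trivial on $D_i\cap\ker\psi_\zeta$ for some $i$, then some
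$\psi_\zeta^t\chi$ is trivial on $D_i$, and $f$ vanishes there by \eqref{euler}.

Assume that this does not happen. Fix $e$, and take $j$ so large that $\chi$ modulo $p^e$
factors through $\A_j$. For large $j$, each decomposition group of $K'$ above $Q_j$
contains an element on which $\chi$ is congruent modulo $p^e$ to a fixed number different
from $1$. This element is unipotent on $E[p^e]$. So the local groups $H^0$ and $H^2$ of
$V=E[p^e]\otimes\cO(\chi)$ have order bounded independently of $e$ and $j$. By the Euler
characteristic formula the same holds for $H^1$.

Suppose that the conclusion fails. Then $\theta(\chi)\theta(\chi^{-1})\ne0$ by
\eqref{prod}. Proposition \ref{ES} now gives an $e_0$, independent of $e$, such that
$p^{e_0}$ kills $\Sel^{Q_j}(K',V)$ for all large $j$ in the subsequence. By
\eqref{control} this group contains the dual of the cokernel of a square matrix over
$\cO/p^e$ with determinant $g_j(\psi_\zeta\chi)$. This determinant is zero for large $j$.
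By \eqref{gens} the cokernel has at most $2m$ generators. So it is not killed by $p^{e_0}$
if $e>2me_0$, a contradiction.
\end{proof}

\section{A rigidity property of power series}

We use a theorem of Monsky \cite[Thm.~2.6]{Mo}. Consider the pairs $(\zeta,\zeta')$ of
$p$-power roots of unity such that a given ideal of $\zp[[x,x']]$ vanishes at
$(\zeta-1,\zeta'-1)$. Either every pair has this property, or these pairs form a finite
union of points and of sets $\{\zeta^a\zeta'^{a'}=\eta\}$, where $\eta$ is a root of unity
and $a,a'\in\zp$ are not both divisible by $p$.

\begin{lem}\label{rigid}
Let $f,g\in\zp[[x,w]]$ satisfy the following conditions.
\begin{enumerate}
\item The homogeneous parts of lowest degree of $f$ and of $g$ lie in
$\zp^\times\prod_{i=1}^m(x^2-y_i^2)$.
\item $f((1+x)^{-1}-1,w)\doteq f(x,w)$.
\item For every $p$-power root of unity $\zeta\ne1$, each zero of $g(\zeta-1,w)$ is a zero
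of $f(\zeta^t-1,w)$ for some integer $t$.
\end{enumerate}
Then $f\doteq g$.
\end{lem}

\begin{proof}
Parts of lowest degree are multiplicative. So, over any $\cO$, the lowest part of a
non-unit divisor of $g$ is a unit times a non-empty product of distinct forms $x\pm y_i$.
In particular such a divisor vanishes at the origin, and $g$ is squarefree. It suffices to
show that each irreducible factor $h$ of $g$ divides $f$. Then $g$ divides $f$, and the
quotient is a unit by (1).

Use the coordinates $y_1$ and $w'=(y_2-y_1,\dots,y_m-y_1,z)$. By (1) and the preparation
theorem, we may replace $h$ and $f$ by distinguished polynomials in $y_1$. Let
\[
R(x,x',w')=\mathrm{Res}_{y_1}\bigl(h(x,w),f(x',w)\bigr).
\]
By (3), for each $\zeta\ne1$ the finite product $\prod_tR(\zeta-1,\zeta^t-1,w')$ vanishes at
every point $w'$. So one of its factors is zero. Hence the ideal generated by the
coefficients of $R$, as a series in $w'$, vanishes at infinitely many pairs
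$(\zeta,\zeta^t)$.

By Monsky's theorem this ideal vanishes on a set $\{\zeta'=\eta\zeta^a\}$ with $a\in\zp$.
Indeed, a set $\{\zeta^a\zeta'^{a'}=\eta\}$ with $p\mid a'$ contains only finitely many
pairs in which the order of $\zeta'$ is at most that of $\zeta$. It follows that
$R(x,\eta(1+x)^a-1,w')=0$. So $h$ and $f(\eta(1+x)^a-1,w)$ have a common non-unit divisor
over $\zp[\eta]$.

This divisor vanishes at the origin, whence $f(\eta-1,0)=0$. As $f(x,0)\doteq x^{2m}$, we
get $\eta=1$, and therefore $h$ divides $f((1+x)^a-1,w)$. The lowest part of the latter
series is a unit times $\prod_i(a^2x^2-y_i^2)$, and it is divisible by some $x\pm y_i$.
Hence $a=\pm1$, and $h$ divides $f$ by (2).
\end{proof}

\section{The main conjecture}

\begin{thm}\label{abelian}
Assume {\rm(H1)--(H3)} and let $K=k_n$. Then $\cL^\emptyset_{\tilde K/K}$ lies in
$\La(G(\tilde K/K))$ and generates the characteristic ideal of $X(\tilde K)$.
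\end{thm}

\begin{proof}
Let $b\in\mathcal B$. By Propositions \ref{lead} and \ref{integral} and Corollary
\ref{zeros}, the series $f_b$ and $g_b$ satisfy the hypotheses of Lemma \ref{rigid}. So
$f_b\doteq g_b$.

Write $p^\delta f=qg+r$ in $\zp[[T,x,w]]$, by Weierstrass division with respect to $y_1$ in
the coordinates of that lemma. For every $b\in\mathcal B$ we get $r_b=0$ and
$q_b\doteq p^\delta$. The infinitely many elements $1+T-(1+x)^b$ are pairwise non-associate
primes, also modulo $p$. Hence $r=0$ and $q$ is divisible by $p^\delta$. The series
$q/p^\delta$ has unit constant term, so $f\doteq g$ in $\zp[[T,x,w]]$.

Now put $x=y_1=\dots=y_m=0$. By \eqref{euler} we obtain
\[
\cL^\emptyset_{\tilde K/K}\prod_i(\sigma_i-1)^2\doteq
\xi^\emptyset_{\tilde K/K}\prod_i(\sigma_i-1)^2
\]
in the domain $\La(A)$. The $\sigma_i$ are non-trivial in $A$, so the product cancels.
\end{proof}

\begin{thm}\label{main}
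Assume {\rm(H1)--(H3)}, and let $k_\infty/k$ be a $p$-adic Lie extension of free type with
$G$ torsion free. Then $X(k_\infty)$ is finitely generated over $\La(H)$. It has a
characteristic element $\cL_E\in\La(G)_\T^\times$ such that $\cL_E(\rho)$ is defined and
equals $L^*(\rho)$ for every Artin representation $\rho$ of $G$.
\end{thm}

\begin{proof}
Let $M\supseteq k_\infty$ have Galois group $\mathcal W=\La(\Gamma)^r\rtimes\Gamma$ over
$k$. Let $M_n$ be the abelian extension of $k_n$ in $M$ with group $A_n$. Since $A_n$ is
torsion free, $M_n$ lies in $\tilde k_n$. In particular $M=\bigcup M_n$ is unramified
outside $p$.

By Proposition \ref{alg}, $X(M)$ is the cokernel of a square matrix $\Theta=\gamma-B$ over
$\La(\mathcal W)$. By \eqref{control}, $\det_n\Theta$ generates the Fitting ideal of
$X(M_n)$ over $\La(A_n)$. So Theorem \ref{abelian} gives units $u_n$ with
\[
\cL^\emptyset_{M_n/k_n}=u_n\,{\det}_n\Theta .
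\]
The left hand sides form a compatible family, because $L^*$ is multiplicative and depends
only on the induced representation. The $\det_n\Theta$ form a compatible family as well,
and their images in $\La(B_n)$ are non-zero. Hence $(u_n)$ is compatible. Theorem \ref{K1}
provides $u\in\La(\mathcal W)^\times$ with $\det_nu=u_n$.

The image of $\Theta$ over $\La(G)$ has cokernel $X(k_\infty)$, which is therefore finitely
generated over $\La(H)$. This image is invertible over the local ring $\La(G)_\T$. Let
$\cL_E\in\La(G)_\T^\times$ represent the class $[u][\Theta]$ in $K_1(\La(G)_\T)$. By
construction it is a characteristic element of $X(k_\infty)$. Every irreducible Artin
representation of $\mathcal W$ has the form $\rho=\Ind_{U_n}^{\mathcal W}\chi$, with $\chi$ a
character of $A_n$. If $\rho$ factors through $G$, then \eqref{ind} gives
$\cL_E(\rho)=\chi(u_n\det_n\Theta)=L^*(\chi)=L^*(\rho)$.
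\end{proof}

\begin{cor}\label{bsd}
In the situation of the theorem, let $L\subset k_\infty$ be finite and Galois over $k$.
\begin{enumerate}
\item An irreducible representation $\rho$ of $G(L/k)$ occurs in
$X(L)\otimes\overline{\Q}_p$ if and only if $L(E,\rho,1)=0$.
\item If $L(E/L,1)\ne0$, then $E(L)$ is finite, and the $p$-primary part of the
Tate--Shafarevich group of $E$ over $L$ has order
\[
\Bigl|\,\sqrt{|D_L|}\;L(E/L,1)\big/(\Omega_+\Omega_-)^{[L:\Q]/2}\Bigr|_p^{-1}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
The module $X(L)$ is the cokernel of $\Theta$ over $\zp[G(L/k)]$, and $\det\rho(\Theta)$ is a
unit multiple of $L^*(\rho)$. The Euler factors at $p$ in $L^*$ are units by (H1). The values
$L(E,\rho,1)$ and $L(E,\rho^\vee,1)$ vanish together. This gives (1), and the regular
representation gives (2).
\end{proof}

The Tamagawa numbers of $E$ over $L$ and the order of $E(L)$ are prime to $p$. So (2) is the
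$p$-part of the Birch and Swinnerton-Dyer formula.

\subsection{The false Tate curve case}

\begin{cor}\label{tate}
Let $k=\Q(\mu_p)$ and assume {\rm(H1)--(H3)}. Let $a$ lie in the group generated by the
elements $1-\zeta$, for $1\ne\zeta\in\mu_p$, and suppose that $a$ is not a $p$-th power in
$k_{cyc}$; for instance $a=p$. Then the conclusion of Theorem \ref{main} holds for
$k_\infty=\Q(\mu_{p^\infty},a^{1/p^\infty})$.
\end{cor}

\begin{proof}
The element $a$ is the first term of a norm compatible sequence of cyclotomic $p$-units. So
its Kummer class lifts to $H^1(k,\La(\Gamma)(1))$, and the $\Gamma$-module $\La(\Gamma)(1)$
is free of rank one. Restriction gives a $\Gamma$-equivariant homomorphism
$G_{k_{cyc}}\to\La(\Gamma)(1)$. Its composite with the augmentation is the Kummer character
of $a$, which is surjective. By Nakayama's lemma the homomorphism itself is surjective, so
$k_\infty$ is of free type.
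\end{proof}

\begin{ex}
Let $E=X_0(17)$, $p=7$ and $k=\Q(\mu_7)$. Here $a_7=4$ and $\Delta_E=-17^4$, and (H1) and
(H2) hold. A computation with Manin symbols gives the real and imaginary parts of the modular
symbols $\{0,a/7\}$, for $a=1,2,3$. Up to $7$-adic units, the two vectors are
$(-1,-1,3)\,\Omega_+$ and $(1,1,1)\,\Omega_-$. Together with $L(E,1)=\Omega_+/4$, this shows
that $L^*(\eta)$ is a unit for all six characters $\eta$ modulo $7$. The integral form of
Kato's divisibility \cite[Thm.~17.4]{K1} then gives (H3). So the main conjecture holds for
$E$ over $\Q(\mu_{7^\infty},7^{1/7^\infty})$, and $L(E,\rho,1)\ne0$ for every Artin
representation $\rho$ of its Galois group over $k$.
\end{ex}

\subsection{The imaginary quadratic case}

\begin{cor}\label{uncond}
Let $E$ be a semistable elliptic curve over $\Q$. Let $k$ be an imaginary quadratic field of
discriminant prime to $N$ over which $E$ has root number $+1$. For all primes $p$ in a set of
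density one, the conclusion of Theorem \ref{main} holds for every torsion free pro-$p$
$p$-adic Lie extension of $k$ which is unramified outside $p$, contains $k_{cyc}$ and is
abelian over it.
\end{cor}

\begin{proof}
By theorems of Serre, (H1) holds for a set of primes of density one. For all but finitely
many ordinary $p$, the cyclotomic main conjecture holds for $E$ and for its twist by $k$
\cite[Thm.~1.1.2]{BCS}, and both $\mu$-invariants vanish \cite[Thm.~1.1]{GZ}. This gives (H3).

Suppose also that $p$ does not divide the class number of $k$. Let $\mathcal X$ be the Galois
group of the maximal abelian pro-$p$ extension of $k_{cyc}$ unramified outside $p$. Class
field theory gives $\mathcal X_\Gamma\cong\zp$, so $\mathcal X$ is cyclic. It has
$\La(\Gamma)$-rank one, so it is free. All the extensions in question are therefore of free
type.
\end{proof}

Every group $(\La(\Gamma)/(h))\rtimes\Gamma$, with $h$ a distinguished polynomial, occurs in
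this corollary.

\end{document}
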